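# A Cartan–Hadamard Three-Manifold with No Complete Ricci Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete metric on $\mathbb R^3$, with sectional curvature at most $-1$, that is not the initial value of any complete solution of

$$\frac{\partial g}{\partial t}=-2\,\mathrm{Ric}(g)$$

on any time interval. No curvature bound or symmetry is imposed on the solution, and the curvature of the initial metric can be made to diverge as slowly as we wish. Thus in dimension three, unlike dimension two, an upper curvature bound does not give short-time existence.

The obstruction is a compact negatively curved ball that no complete Ricci flow can carry beyond a fixed time. Inside it the flow builds a long thin tube around a contractible loop, and the tube traps a minimal sphere. We discuss the pseudolocality estimate that isolates this ball from its surroundings, the axially symmetric flows that arise in the limit, and the model solutions from which the ball is assembled. We close with an application to closed hyperbolic manifolds.

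## 1. Introduction and background

### 1.1. The short-time existence problem

All manifolds are smooth, and three-dimensional unless stated otherwise.

**Definition 1.1.** A **complete Ricci flow** on $M\times[0,T]$ is a solution of $\partial_tg=-2\,\mathrm{Ric}$, smooth on $M\times[0,T]$, for which every $g(t)$ is complete.

Shi [20] proved that every complete metric of bounded curvature starts a complete Ricci flow. On surfaces an upper curvature bound suffices (Topping [22]), and even that can be dropped (Giesen–Topping [8]). In higher dimensions a sequence of thinner and thinner necks obstructs existence; see Topping [23] for the expectation and [25] for a proof.

Thin necks carry large positive curvature. This leaves the question of whether an upper curvature bound restores existence, in particular on a **Cartan–Hadamard manifold** (complete, simply connected, $\sec\le0$). Such a manifold has infinite injectivity radius and contains no closed minimal surface. We answer the question in the negative.

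**Theorem 1.2 (Non-existence under an upper curvature bound).** *There is a complete metric on $\mathbb R^3$ with $\sec\le-1$ that is not the initial value of a complete Ricci flow on $[0,T]$ for any $T>0$. Given any function $\Phi$ with $\Phi(d)\to\infty$ as $d\to\infty$, the metric can be chosen so that $|\mathrm{Rm}|\le\Phi(d(0,\cdot))$ outside a compact set.*

Call a metric on $\mathbb R^3$ **standard at infinity** if outside a compact set it is isometric to the exterior of a ball in a rescaled hyperbolic space.

**Theorem 1.3 (A local obstruction).** *There are a negatively curved metric $g^*$ on $\mathbb R^3$, standard at infinity, a geodesic ball $B^*$ of $g^*$, and a number $T^*$ such that no complete Ricci flow on $[0,T^*]$ has an initial metric containing an isometric copy of $B^*$.*

**Remarks:**

1. The last assertion of Theorem 1.2 shows that the lower curvature bound in Shi's theorem cannot be replaced by a growth condition, even in negative curvature.
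2. We make no assertion about incomplete flows or about dimensions above three.

### 1.2. The geometry of the construction

Consider an axially symmetric metric $g=h+w^2d\theta^2$. Here $h$ is a metric on a half-plane, the **base**, and $w$ vanishes on the axis. Nonpositive curvature makes $w$ convex, so $w$ has no local minimum off the axis. The flow can nevertheless create one.

We let the graph of $\log w$ contain a long valley with very steep walls. Under the flow the valley fills in, but one section fills much later than its two neighbours and is left as a deep basin. Measured at the scale $\sqrt t$, the perimeter of the basin then shrinks while its depth stays large. The basin becomes a long thin finger in the base, or a solid torus in space.

A $\theta$-orbit in the finger is almost geodesic and bounds a disc of controlled area. Hamilton's estimate for minimal discs forces this area towards zero. When it is nearly zero, a cross-sectional torus of the finger can be compressed to a sphere that is too small to slip off the finger. Such a sphere cannot persist in a smooth flow.

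### 1.3. Some comparisons with earlier methods

The area arguments are Hamilton's [9, 10]. The warped product equations are those of List [15] and Lott–Sesum [16]. Section 2 adapts Perelman's pseudolocality [17] and Wang's local entropy [24] to unbounded curvature. Transporting an approximate Killing field and estimating it by the Anderson–Chow inequality is Brendle's method [3]. Lemma 3.3 follows a pattern used by Chen [5] and Simon–Topping [21], and Lemma 5.1 compares two flows through a PDE–ODE system, as in Kotschwar [14]. The slow interpolation in Lemma 3.1 goes back to Farrell–Jones [7].

### 1.4. Notation and quoted results

We write $R$ for the scalar curvature and $\Box=\partial_t-\Delta_g$. A **worldline** is a curve $t\mapsto(x,t)$. The positive constants $c,C$ may change from line to line. Besides Shi's derivative estimates, Hamilton's compactness theorem and Hamilton–Ivey pinching, we use the following facts.

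**(F1)** [17, Lemma 8.3]. If $|\mathrm{Rm}|\le r^{-2}$ on $B_t(x,r)$, then $\Box d_t(x,\cdot)\ge-C/r$ outside this ball, in the barrier and distributional senses. If $|\mathrm{Rm}|\le r^{-2}$ along a minimizing geodesic, its length decreases at rate at most $C/r$.

**(F2)** [5]. A complete flow has $R\ge-3/(2t)$. If $|\mathrm{Rm}|\le1$ on $B_0(x,1)$ and $|\mathrm{Rm}|\le1/t$ on $B_t(x,1)$, then $|\mathrm{Rm}|\le C$ on $B_t(x,\frac12)$.

**(F3)** [9, §12], [10, §11]. Suppose that a flow on a closed manifold has $R\ge-3/(2(t+t'))$. Let $a(t)$ be the least area of an essential sphere, of a disc spanning a fixed curve, or of an annulus spanning two fixed curves. Then, for upper forward derivatives,

$$a'\le\frac{3a}{4(t+t')}-2\pi\chi+\int_{\text{boundary}}|k|,$$

where $\chi=2,1,0$ respectively and $k$ is the curvature vector. Minimizers exist by [19, 12]. An annulus may degenerate to two discs, which only improves the inequality. The flow equation is used only along the minimizer.

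**(F4)** [1], [3, §5]. If a vector field solves $\partial_tX=\Delta X+\mathrm{Ric}(X)$, then $\Box|X|^2\le0$ and $\mathcal L_Xg$ solves the Lichnerowicz heat equation. If $R+b\ge1$ and $|\mathrm{Rm}|\le C(R+b)$ for a constant $b>0$, then $q=|\mathcal L_Xg|^2/(R+b)^2$ satisfies

$$\Box q\le2\langle\nabla\log(R+b),\nabla q\rangle+C'q.$$

**(F5)** [17, Theorem 12.1], [13]. In uniformly noncollapsed and pinched flows, blow-up limits at points of diverging curvature are $\kappa$-solutions. In particular, a curvature bound at a point extends to a two-sided parabolic neighbourhood. The proof is by blow-up, and applies on a compact domain if the curvature is bounded within distance one of its boundary. A noncompact $\kappa$-solution is covered by the round cylinder or is the Bryant soliton [3].

## 2. Pseudolocality for complete Ricci flows

In this section we obtain the local control that we need on flows whose curvature may be unbounded. For $u=(4\pi\tau)^{-3/2}e^{-f}$ put

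$$\mathcal W(u,\tau)=\int\big[\tau(|\nabla f|^2+R)+f-3\big]u.$$

Let $\mu_t(U,\tau)$ be its infimum at time $t$ over probability densities with $\sqrt u\in C_c^\infty(U)$.

**Lemma 2.1 (Local entropy).** *Let $g$ be a complete Ricci flow on $[0,T]$. Let $\varrho\ge0$ be a function such that $\{\varrho\le2A\}$ is compact, with $|\nabla\varrho|\le1$ and $\Box\varrho\ge0$ on this set. If $T+\tau_1\le cA^2$, then*

$$\mu_T(\{\varrho<A\},\tau_1)\ge\mu_0(\{\varrho<2A\},\tau_1+T)-C(\tau_1+T)A^{-2}.$$

**Proof:** By starting at a small positive time and using (F2), we may assume that $R$ is bounded below. By (F1) there is a proper function $\tilde d\ge0$ with $|\nabla\tilde d|\le1$ and $\Box\tilde d\ge0$. Fix a test density $u_*$ at time $T$ and a small $\varepsilon>0$.

For large $D$, extend the metrics from $\{\tilde d\le D+2\}$ to any smooth family on a closed manifold. Put

$$\eta=\min\{(D-\tilde d)_+^{-2},m\},$$

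extended by the constant $m$. Then $\Box\eta\ge-6\eta^2$. Choose a smooth $V$ with $7\eta\le V\le8\eta$ and $|\nabla V|\le C\eta^{3/2}$. Below, $o(1)$ refers to letting $m\to\infty$ and then $D\to\infty$.

Let $\zeta$ be a nonincreasing cutoff function of $\varrho/A$, equal to $1$ for $\varrho\le A$ and to $0$ for $\varrho\ge3A/2$. Solve

$$\begin{aligned}\Box H&=0,& H(0)&=\varepsilon+(1-\varepsilon)\zeta^2,\\ -\partial_tu&=\Delta u-Ru-Vu,& u(T)&=u_*/H.\end{aligned}$$

By approximation we may treat $u(T)$ as positive. The maximum principle gives $\varepsilon\le H\le1$ and $H\ge\zeta^2-CtA^{-2}$. It also bounds $u$ from above, and hence $f$ from below, independently of $D$ and of large $m$. Bernstein's argument with a cutoff in $\tilde d$ bounds $|\nabla H|$ on $\{\tilde d\le D+1\}$ independently of $D$. For large $m$ we have $\frac d{dt}\int\eta u\ge\frac12\int\eta^2u$, so

$$\sup_t\int\eta u+\int_0^T\!\!\int\eta^2u\le CD^{-2}.\tag{2.1}$$

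With $\tau=\tau_1+T-t$, consider

$$\begin{aligned}I(t)&=\int H\big[\tau(|\nabla f|^2+R)+f-3\big]u+2\tau\int\langle\nabla H,\nabla u\rangle\\&=\mathcal W(Hu,\tau)-\int\Big(\tau\frac{|\nabla H|^2}H-H\log H\Big)u.\end{aligned}\tag{2.2}$$

This is the integral of $H$ against Perelman's Harnack expression. So $I'\ge0$ when $V=0$ and the metrics solve the flow [17, §9]. The potential adds to $I'$ the terms

$$\int H\Big[V\big(\tau(|\nabla f|^2+R)+f-4\big)-2\tau\langle\nabla V,\nabla f\rangle\Big]u+2\tau\int\langle\nabla H,\nabla V-V\nabla f\rangle u.$$

On $\{\tilde d\le D+1\}$ the integrand is at least $-C_\varepsilon(\eta+\eta^2)u$, by Cauchy–Schwarz.

Outside that set $\eta=m$, and constants may depend on the extension but not on $m$. There the failure of the flow equation contributes $O(1+|\nabla f|^2+|f|)u$. The terms in $|\nabla f|^2$ and $f_+$ are absorbed by those carrying the factor $V$. The remainder is $O(m)u$, whose space-time integral is $O(1/m)$ by (2.1). Hence

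$$\mathcal W(u_*,\tau_1)\ge I(T)\ge I(0)-o(1).$$

At time $0$ we have $\int Hu=1-o(1)$ and $\int u\le1+CTA^{-2}+o(1)$. Since $I$ is linear in $H$, the constant part $\varepsilon$ of $H(0)$ contributes $\varepsilon\mathcal W(u,\tau)\ge-O(\varepsilon)$. For the part $\zeta^2$ use the second line of (2.2), together with $-\zeta^2\log\zeta^2\le1-\zeta^2$. Finally let $\varepsilon\to0$. ∎

**Proposition 2.2 (Pseudolocality).** *If a complete Ricci flow has $|\mathrm{Rm}|\le r^{-2}$ and $\mathrm{inj}\ge r$ on $B_0(x,r)$, then $|\mathrm{Rm}|\le Cr^{-2}$ on $B_0(x,r/2)$ for $t\le cr^2$. The constants are universal.*

**Proof:** By scaling, (F1) and (F2), it suffices to take $r=1$ and to prove $t|\mathrm{Rm}|\le1$ on $B_t(x,\sqrt t)$ for a uniform time. Suppose that in a sequence of flows equality first occurs at times $t_i\to0$.

Up to time $t_i$, Lemma 2.1 applies with $\varrho=d_t(x,\cdot)+C\sqrt t$, where the distance is made constant near $x$. Hence the entropy on a ball of fixed radius is at least $-o(1)$ at all scales tending to zero.

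Rescale so that $t_i=1$. Maximize $t|\mathrm{Rm}|(1-d_t(x,\cdot)/A_i)_+^2$ over $t\le1$, where $A_i\to\infty$ slowly, and rescale by the curvature at the maximum point. By (F1) and the entropy bound, a subsequence converges to a complete nonflat flow of bounded curvature on $[-\frac14,0]$, on which $\mathcal W\ge0$ at all scales. Its conjugate heat kernels have $\mathcal W\le0$, with equality only in flat space [17, §9], [4]. This is a contradiction. ∎

## 3. Axially symmetric limit flows

### 3.1. Metrics that are standard at infinity

**Lemma 3.1 (Attaching a hyperbolic end).** *Let $g$ be a Cartan–Hadamard metric. Let $\Theta$ be a smooth function that is concave and nonincreasing in $d=d(o,\cdot)$, and that vanishes with slope $-\kappa<0$ at $d=\rho$. Then $\Theta^{-2}g$ is complete on $B(o,\rho)$, with sectional curvatures*

$$\Theta^2\sec_g(\Pi)+\Theta\,\mathrm{tr}_\Pi\nabla^2\Theta-|\nabla\Theta|^2\le\Theta^2\sec_g(\Pi)-|\nabla\Theta|^2.\tag{3.1}$$

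*It can be made standard at infinity by a change arbitrarily near $d=\rho$, in which the curvature stays arbitrarily close to $-\kappa^2$. Isometries fixing $o$ are preserved.*

**Proof:** Formula (3.1) is the conformal change formula, together with the convexity of $d$. With $y=\rho-d$ the metric is $(\kappa y)^{-2}(b\,dy^2+G_y)$, where $b=1+O(y)$ and the $G_y$ are metrics on $S^2$. Hyperbolic space has the same form, with $b=1$ and $G_y=(1-y^2/4)^2g_{S^2}$. Interpolate linearly between the two with a cutoff function of $\epsilon\log y$. This changes the curvature by $O(\epsilon)+O(y)$. ∎

### 3.2. Construction of the limit flow

**From here to the end of Section 6 we assume that Theorem 1.3 is false.**

Let $g_0=h_0+w_0^2d\theta^2$ be a Cartan–Hadamard metric on $\mathbb R^3$ whose curvature is bounded with all derivatives. Apply Lemma 3.1 with $\Theta=1-d^2/k^2$ and $o$ on the axis. We obtain rotation-invariant, negatively curved metrics $g_k^*$, standard at infinity, that converge locally smoothly to $g_0$. Their curvature is at most $\sup|\mathrm{Rm}(g_0)|+o(1)$ in norm.

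By our assumption, for every $i$ there is a complete Ricci flow $g_k$ on $[0,k]$ whose initial metric contains the ball $\{d\le i\}$ of $g_k^*$. We choose $i$ very large in terms of $k$, with the following consequences.

**The shell.** By Proposition 2.2, compactness, and uniqueness for bounded curvature [6], applied on successive time intervals, $g_k$ is as close as we wish to the expanding hyperbolic flow on $\{i/8\le d\le3i/4\}$.

The maximum principle gives Hamilton–Ivey pinching inside this shell. It also gives $R\ge-3/(2(t+t'))$ with $t'=c/\sup|\mathrm{Rm}(g_0)|$. Lemma 2.1, with $\varrho$ spatially constant inside the shell and increasing across it, gives noncollapsing on bounded time intervals, uniformly in $k$. Thus (F5) applies.

Doubling across the shell gives a closed manifold $\hat M_k$. Its metrics solve the flow outside a collar, in which the geometry is bounded at a scale tending to infinity with $k$. By the monotonicity formula, minimal surfaces of bounded area avoid this collar. Thus (F3) applies as well.

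**An approximate Killing field.** Solve $\partial_tX_k=\Delta X_k+\mathrm{Ric}(X_k)$ on $\{d\le3i/4\}$ with zero boundary values. As initial value take $\partial_\theta$, cut off near the boundary. Then $|X_k|\le e^{Ci}$, so $|\mathcal L_{X_k}g_k|\le e^{Ci}$ on $\{d=i/2\}$, where $C$ may depend on $k$.

In the shell the inequality (F4) has bounded coefficients. Compare with $\exp(C_\lambda t+Ci+\lambda(\bar d-i/2))$, where $\bar d$ is a smoothing of $\max(d,i/4)$ and $\lambda$ is large. For large $i$ we find

$$|\mathcal L_{X_k}g_k|\le k^{-1}(1+|\mathrm{Rm}|)\quad\text{on }\{d\le i/4\}.\tag{3.2}$$

For the limit flow constructed next we put

$$\delta(x,t)=\sup_{\eta>0}\,\mathrm{dist}_t\big(x,\{w\le\eta\}\big).$$

We call $\delta$ the **distance to the axis**. Singular points of the limit are thereby counted as part of the axis.

**Proposition 3.2 (The limit flow).** *A subsequence of the $g_k$ converges smoothly to a Ricci flow $g=h+w^2d\theta^2$ with $g(0)=g_0$. It is defined on a rotation-invariant open set $\Omega\subset\mathbb R^3\times[0,\infty)$ that contains $\{t=0\}$ and the past worldline of each of its points. On each bounded time interval there are $\eta_0,C$ such that:*

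*(i) for each $\eta>0$, the set $\{w\ge\eta\}$ is closed in space-time, and the curvature and its derivatives are uniformly bounded on the past worldlines of its points;*

*(ii) where $w\le\eta_0$, we have $|\nabla w|\le2$ and $\delta\le Cw$, and for large $k$ the orbit bounds a disc of $g_k$-diameter at most $Cw$ and area at most $Cw^2$.*

**Proof:** Pass to a subsequence along which the maximum curvature on each rational box $\bar U\times[0,t]$ is either bounded or divergent. Let $\Omega$ be the union of the relative interiors of the bounded boxes, and take a limit $g$ there. By (F5), $\Omega$ contains every limit of points whose past worldlines have uniformly bounded curvature.

By (3.2) and interior estimates, $\mathcal L_{X_k}g_k\to0$ smoothly on $\Omega$. Since $\Delta X+\mathrm{Ric}(X)$ is a linear combination of traces of $\nabla\mathcal L_Xg$, also $\partial_tX_k\to0$. So $X_k\to\partial_\theta$, this field is Killing, and $\Omega$ is rotation-invariant. Put $w=|\partial_\theta|$ and $e=\partial_\theta/w$.

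Consider a point of $\Omega$ with large curvature $r^{-2}$. By (F5) and (3.2), a $Cr$-neighbourhood of its orbit in $g_k$ subconverges to a smooth manifold with an isometric circle action. This neighbourhood is covered by necks and caps, and these cannot close up because they lie in $\mathbb R^3$. Hence some level set of the distance from the orbit, at distance at most $Cr$, has a spherical component. That sphere is invariant, so it contains a fixed point.

As $r\to0$, the rescaled limit is therefore a cylinder or a Bryant soliton, and $\partial_\theta$ becomes a unit-speed rotation about an axis at bounded distance. In both models $|\nabla w|\le1$, the derivative $\nabla\partial_\theta$ is bounded, and $R<4\,\mathrm{Ric}(e,e)$.

If instead $w$ is small, both absolutely and compared with the curvature scale, then noncollapsing puts the orbit in a convex, almost Euclidean ball. Its centre of mass is a fixed point.

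These two cases give, on all of $\Omega$,

$$|\mathrm{Rm}|\le C(1+w^{-2}),\qquad R-4\,\mathrm{Ric}(e,e)\le C.$$

Thus $\partial_t\log w=-\mathrm{Ric}(e,e)\le C$, and (i) follows. The same two cases give (ii). Note that by (i), a geodesic to the fixed point stays in $\Omega$ until $w$ tends to zero.

Finally, the twist $\omega=*(\partial_\theta^\flat\wedge d\partial_\theta^\flat)$ vanishes initially. The curvature form $w^{-3}\omega\,dA_h$ of the circle bundle has time derivative $\mathrm{div}_h(w^{-3}\nabla\omega)\,dA_h$. Equivalently,

$$\Box\omega=-4\langle\nabla\log w,\nabla\omega\rangle+\big(R-4\,\mathrm{Ric}(e,e)\big)\omega.$$

On $\{w=\eta\}$ we have $|\omega|\le C\eta$. On $\{w\ge\eta\}$ the coefficients are bounded and $\omega$ grows at most exponentially. The maximum principle gives $|\omega|\le Ce^{Ct}\eta$, so $\omega=0$ and the metric remains a warped product. ∎

By (i) and (ii), $\delta$ is continuous, and closed balls of radius less than $\delta$ are compact, locally uniformly in time.

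Let $a(x,t)$ be the upper limit, as $k\to\infty$, of the least area of a disc in $\hat M_k$ spanning the orbit of $x$. An orbit has total curvature $2\pi|\nabla w|$. Thus, for any path $\gamma$ from $x$ to $y$,

$$a(x,t)\le a(y,t)+2\pi\int_\gamma w\,ds,\qquad\partial_ta\le\frac{3a}{4t}-2\pi+2\pi|\nabla w|,\tag{3.3}$$

where the second inequality holds in integrated form.

### 3.3. Estimates away from the axis

From now on, points, balls and areas of a limit flow refer to the base. Let $K$ be its Gauss curvature, and put

$$\phi=\log w,\qquad P=|\nabla\phi|^2,\qquad S=2K-P.$$

The operator $\Box$ remains three-dimensional. The flow equations give [15, 16]

$$\begin{gathered}\Box\phi=0,\qquad\partial_th=-2Kh+2\nabla^2\phi+2\,d\phi^2,\qquad\partial_t\,dA=(-2K+\Delta_h\phi+P)\,dA,\\ \Box P=-2|\nabla_h^2\phi|^2-2P^2,\qquad\Box S\ge S^2.\end{gathered}\tag{3.4}$$

We record three consequences.

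First, by the minimum principle for $\phi$, the axis cannot appear inside a region on whose parabolic boundary $w$ is bounded away from zero.

Second, $u=(|\nabla\phi|-2/w)_+$ satisfies $\Box u\le-u^3$, and it vanishes where $w\le\eta_0$. Hence

$$|\nabla w|\le2+w/\sqrt{2t}.\tag{3.5}$$

Third, suppose that from time $t'$ on we have $\delta(x,t)\ge D\ge4r$ and $|\mathrm{Rm}|\le r^{-2}$ on $B_t(x,r)$. Then (F1) and the usual barrier give

$$\max(2P,-S)\le\frac1{t-t'}+\frac{CD/r}{(D-d_t(x,\cdot))^2}\quad\text{on }B_t(x,D).\tag{3.6}$$

**Lemma 3.3 (Regularity away from the axis).** *Given $C_0,T,\rho$, there are $C,D$ with the following property. Suppose that, after a parabolic rescaling and a time translation of a limit flow,*

- *$|\mathrm{Rm}|\le C_0$ on $B_t(x,1)$ and $\mathrm{Area}\,B_t(x,1)\ge1/C_0$ for $\frac12\le t\le1$;*
- *$\mathrm{Area}\,B_1(x,r)\ge r/C_0$ for $1\le r\le D$;*
- *$\delta(x,t)\ge D$ for $\frac12\le t\le T'$, where $1\le T'\le T$.*

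*Then for $1\le t\le T'$, on $B_t(x,\rho)\cup B_1(x,\rho)$, we have $|\mathrm{Rm}|+|\nabla\mathrm{Rm}|+|\nabla\phi|\le C$, and the base has injectivity radius at least $1/C$.*

**Proof:** Assume provisionally that $|\mathrm{Rm}|\le\Lambda^2$ on $B_t(x,1/\Lambda)$. We derive bounds independent of $\Lambda$, provided $D$ is large in terms of $\Lambda$. A continuity argument then removes the assumption.

By (3.6), $P\le3$ and $K\ge-3$ on $B_t(x,D/2)$ for $t\ge\frac34$. Integrating (3.4) along a geodesic gives $\partial_td\le6d+4$, where $d=d_t(x,\cdot)$. So $e^{-6t}(d+1)$ is nonincreasing along worldlines.

Let $\zeta=\zeta_0(e^{-6t}(d+1))$, where $\zeta_0$ is nonincreasing, equals $1$ on $[0,\rho_1]$, and equals $(\rho_1+1-\cdot)_+^3$ from slightly before $\rho_1+1$ on. With primes denoting $d$-derivatives, the Fiala–Hartman inequality [11] gives

$$\int\zeta K\,dA\le2\pi-\int\zeta''\,dA.$$

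Therefore

$$\frac d{dt}\int\zeta\,dA\ge-4\pi+\int(2\zeta''-2|\zeta'|)\,dA\ge-4\pi-C(T)\int\zeta\,dA.$$

If $\rho_1$ is large in terms of $C_0$ and $T$, the integral stays above $1$. By Bishop–Gromov, the base is uniformly noncollapsed at bounded distance from $x$, at all scales below one, for $t\ge\frac34$.

Now maximize $|\mathrm{Rm}|\min\{t-\frac34,(\rho_2-d)_+^2\}$, where $\rho_2=e^{6T}(\rho+2)$. Suppose this maximum had no uniform bound. Rescaling at the maximum point and using (F1), with $\theta$ unwrapped to $\mathbb R$, we would obtain the product of a line with a nonflat ancient surface. That surface has bounded nonnegative curvature and positive asymptotic area ratio, contrary to [17, 11.4]. The remaining bounds follow from Shi's estimates and noncollapsing. ∎

**Lemma 3.4 (Small discs when the axis arrives).** *Given $A$, there are $C$ and $0<\alpha<1$ with the following property. Suppose that $r^2\le t$, $w(x,t)\le r$ and $4r\le\delta(x,t)\le Ar$. Suppose also that for $t-r^2\le t'\le t$ we have $\delta(x,t')\ge\delta(x,t)$ and $|\mathrm{Rm}|\le r^{-2}$ on $B_{t'}(x,r)$. Then for large $k$ the orbit of $x$ bounds a disc of $g_k(t)$-diameter at most $Cr$ and area at most*

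$$Cr^2\big(w(x,t)/r\big)^\alpha.$$

**Proof:** Follow a shortest path from $x$ to $\{w\le\eta\}$, with $\eta$ very small, and put $y=\delta(x,t)-d_t(x,\cdot)$. By (3.6) we have $|\nabla\phi|\le C'/y$, so $w\le w(x,t)(Ar/y)^{C'}$ along the path. By (3.5), also $w\le C(y+\eta)$.

These two bounds give $w\le Cr(w(x,t)/r)^{1/(1+C')}$. Rotate the path, and cap it off using Proposition 3.2(ii). ∎

## 4. Deep basins and trapped spheres

In this section we show that a limit flow cannot contain a deep basin whose orbits bound discs of bounded area. We first bound the speed at which a collapsed region can be destroyed.

**Lemma 4.1 (Finite speed).** *Suppose that a complete three-dimensional Ricci flow has $|\mathrm{Rm}|\le(\ell w)^{-1}$ and $\mathrm{inj}\ge w$ on $B_0(x,\ell)$, where $w,\ell$ are constants with $\ell\ge Cw$. Then for $t\le c\ell w$, on $B_0(x,w)$, we have $|\mathrm{Rm}|\le w^{-2}$ and $\frac12g(0)\le g(t)\le2g(0)$.*

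**Proof:** Scale so that $w=1$. Proposition 2.2 gives a curvature bound $C_*$ for a time $\epsilon$, starting from any unit ball that has $|\mathrm{Rm}|\le1$ and metric within a factor $2$ of $g(0)$. For a large constant $v$, we claim that on $G=\{d_t(x,\cdot)+vt\le\ell/2\}$,

$$|\mathrm{Rm}|<b:=2\ell^{-1}e^{Ct/\ell}+2C_*e^{d_t+vt-\ell/2}.$$

Here $d_t$ is made constant near $x$.

Up to a first failure, (F1) shows that $d_t+vt$ increases at rate at least $v/2$ along worldlines in $G$. Integrating $b$ along them, we find that at depth $C$ inside $G$ we have $|\mathrm{Rm}|\le1$ and the metric has changed by a factor less than $2$.

Apply Proposition 2.2 at these points at time $t-\epsilon$, or directly at time $0$ if $t\le\epsilon$. Since $v\epsilon$ is large, (F1) shows that they cover the time-$t$ slice of $G$. So $|\mathrm{Rm}|\le C_*$ there, and the claim cannot first fail on the boundary of $G$. It cannot first fail inside, because $\Box|\mathrm{Rm}|\le C|\mathrm{Rm}|^2$ while $\Box b>Cb^2$. The claim follows, and with it the lemma. ∎

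**Proposition 4.2 (No deep basins).** *For every $C_0$ there is $T_0$ such that no sequence of parabolically rescaled limit flows, indexed by $n\to\infty$, has the following properties. The base contains a closed disc $Q$ off the axis, and an arc $\Gamma\subset Q$ from $x_0$ to $x_1$, such that:*

*(a) at time $1$, $\mathrm{Area}\,Q\le C_0n$ and $|\nabla\phi|\le1$ on $Q$;*

*(b) at time $1$, $\phi(x_0)+n/C_0\le\phi(x_1)<\min_{\partial Q}\phi$;*

*(c) for $x\in\Gamma$ and $\frac12\le t\le1$, $|\mathrm{Rm}|\le C_0$ on $B_t(x,1)$, $\mathrm{Area}\,B_t(x,1)\ge1/C_0$, and $\delta(x,t)\to\infty$ uniformly;*

*(d) $\delta\ge1$ on $Q$ for $1\le t\le T_0$;*

*(e) at time $1$, $\max_\Gamma w+\int_\Gamma w\,ds\to0$, and $a(x_0,1)$ is bounded independently of $n$.*

**Proof:** In this proof $C_1$ denotes constants that depend only on $C_0$. By (a) and (b), the diameter of $\Gamma$ tends to infinity. Hence by (c), balls centred on $\Gamma$ have at least linear area growth, and Lemma 3.3 applies at every point of $\Gamma$.

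*Step 1: An annulus of small area.* Let $H$ be a large constant, to be chosen. Divide $[\phi(x_0),\phi(x_0)+n/C_0]$ into intervals of length $H$. By (a) and the coarea formula, at least half of them contain a regular value whose level set in $Q$ has length at most $C_1$. By (b), such a level set consists of closed curves, one of which separates $x_0$ from $x_1$. This curve meets $\Gamma$, so it lies in a region of bounded geometry.

Inscribe a geodesic polygon in general position in this curve, and extract a simple subpolygon that separates $x_0$ from $x_1$. It lies within distance $1$ of the curve, and its length and number of vertices are at most $C_1$.

We can keep $n/(C_1H)$ of these polygons so that their levels are at least $2H$ apart and all enclose the same endpoint of $\Gamma$. They are then disjoint and nested. So two consecutive ones bound an annulus $\mathcal A$ with

$$\mathrm{Area}_1\,\mathcal A\le C_1H.$$

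Choose a subarc of $\Gamma$ that crosses $\mathcal A$, and let $x_+$ be its outer endpoint.

*Step 2: A short level curve.* By (e) and (3.3), $a(x_+,1)$ is bounded. By (3.3) again, there is $T_1$, independent of $n$ and $H$, such that $|\nabla w|(x_+,t)\le\frac12$ cannot hold throughout $[1,T_1]$.

Let $D'$ be large in terms of $C_0$ and $T_1$. Let $t_*$ be the first time after $1$ at which $\delta(x_+,t)=D'$. Up to time $\min(t_*,T_1)$, Lemma 3.3 gives $w\to0$ and $|\nabla w|\to0$ at $x_+$. Hence $t_*<T_1$.

Until $t_*$ the outer polygon stays within bounded distance of $x_+$. So $\delta$ is large on it, and therefore inside it. Lemma 3.3 now gives bounded geometry at bounded distance from the crossing subarc. Write $C_2$ for constants depending only on $C_0$ and $T_1$.

By (3.6) on $\partial\mathcal A$, by (a), and by the maximum principle,

$$P\le\frac1{2t-1}+\frac1{T_1}\le\frac2t\quad\text{on }\mathcal A.$$

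The same bound holds, by (3.6), at bounded distance from the subarc. By (3.4) and Gauss–Bonnet,

$$\frac d{dt}\mathrm{Area}\,\mathcal A\le\Big(\frac1{2t-1}+\frac1{T_1}\Big)\mathrm{Area}\,\mathcal A+C_2.$$

Choose $H$ large compared with $C_2$. At time $t_*$ we then have $\int_{\mathcal A}|\nabla\phi|\,dA\le C_1H$, and the values of $\phi$ on the two polygons still differ by at least $H$. The coarea formula gives a regular level curve $\sigma$, in the middle third of this range, that separates the polygons and satisfies

$$\mathrm{length}(\sigma)\le C_1.\tag{4.1}$$

Let $\bar w$ be the value of $w$ on $\sigma$ at time $t_*$, so that $\bar w\to0$. Put $\ell=\sqrt{t_*}$. The disc $\Sigma$ bounded by $\sigma$ contains points at distance greater than $2\ell$ from $\sigma$. Let $\mathcal C$ be the set of points of $\Sigma$ within distance $\ell$ of $\sigma$. On $\mathcal C$ the geometry is bounded, and $w$ is within a universal factor of $\bar w$.

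Lemma 3.4 gives $a(x_+,t_*)\to0$. By (e) and (3.3), also $a\to0$ at a point where the subarc meets $\sigma$.

*Step 3: The axis approaches $\sigma$.* We shall choose radii $r_j\to0$. Let $s_j$ be the first time after $t_*$ at which $\min_\sigma\delta=r_j$, and put $s_{-1}=t_*$.

Suppose that at time $s_{j-1}$ the following hold:

- the geometry near $\mathcal C$ is bounded, in the sense of Lemma 3.3, on backward parabolic neighbourhoods of radius much greater than $r_j$;
- $\bar w=o(r_j)$, and $a=o(r_j^2)$ at some point of $\sigma$.

Until $s_j$ we have $\delta\ge r_j$ on $\Sigma$. Apply Lemma 3.3 at the scale $r_j/D$, with universal constants. It gives $|\mathrm{Rm}|\le Cr_j^{-2}$ and $|\nabla w|\le C\bar w/r_j\to0$ near $\mathcal C$, for a time $cr_j^2$ or until $s_j$.

By (3.3) it follows that $s_j-s_{j-1}=o(r_j^2)$. So $g$ changes on $\mathcal C$ by a factor $1+o(1)$. At time $s_j$, Lemma 3.4 gives an orbit over $\sigma$ that bounds a disc of diameter $o(1)$ and area at most $Cr_j^2(\bar w/r_j)^\alpha$, where $\alpha$ is universal.

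Start with $r_0\ge\bar w^{1/4}$ tending to zero sufficiently slowly, and put $r_{j+1}=r_j\bar w^{\alpha/8}$. As long as $r_j\ge\bar w^{1/2}$, the disc has area at most $Cr_j^2\bar w^{\alpha/2}=o(r_{j+1}^2)$, so the step can be repeated. Stop at the first $j$ with $r_j\le\bar w^{1/2-\alpha/5}$. The number of steps is bounded, and $r_j^2\gg\bar w$.

At the final time $s=t_*+o(1)$ we thus have:

- an orbit over $\sigma$ bounding a disc of diameter $o(1)$ and area $o(\bar w)$;
- $|\mathrm{Rm}|=o(1/\bar w)$, and three-dimensional injectivity radius at least $c\bar w$, over $\mathcal C$.

Moreover $\min_\sigma\delta\to0$. So (d) gives $\ell^2\ge T_0-o(1)$.

*Step 4: The trapped sphere.* Fix a large $n$, and then a large $k$. Cut the torus $\sigma\times S^1$ along the orbit just found, and attach two copies of the disc. By (4.1) this gives a map of $S^2$ with area at most $C_1\bar w$.

Choose a compact subsurface $\Sigma'\subset\Sigma$ that contains $\Sigma\setminus\mathcal C$, has distance at least $3\ell/4$ from $\sigma$, and has connected complement. Remove the interior of $\Sigma'\times S^1$ from $\hat M_k$, and double the result. Smooth the metrics in a thin collar of the seam, and call this closed manifold $N$.

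As a cycle, our sphere equals the torus. So it separates $\Sigma'\times S^1$ from the axis homologically, and it is essential in $N$ for the following reason. Take the doubling in Section 3.2 after removing $\Sigma'\times S^1$, so that this set is removed from both halves of $\hat M_k$. An arc joining its two copies meets the torus once. Doubling the arc gives a loop in $N$ with intersection number one with the sphere.

Consider the part of $\mathcal C\times S^1$ at distance between $\ell/3$ and $2\ell/3$ from $\sigma\times S^1$. By Lemma 4.1 it keeps bounded geometry at the scale $\bar w$, and width at least $c\ell$, for a time $c\ell\bar w$. By the monotonicity formula, a minimal surface that crosses it has area at least $c\ell\bar w$.

The double of $(\Sigma\setminus\Sigma')\times S^1$ along the seam is aspherical. So an essential minimal sphere of smaller area cannot reach the seam, in either half of $\hat M_k$.

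Choose $T_0$ so large that $c\ell\gg C_1$. Then (F3) applies to the least area of an essential sphere in $N$, and this area decreases at rate at least $2\pi$. It reaches zero within time $C_1\bar w<c\ell\bar w$. This is impossible for a smooth family of metrics on a closed manifold. ∎

**Remark:** The constant $T_0$ does not depend on the bound for $a(x_0,1)$ in (e). This is what will allow us to satisfy (d) and (e) together.

## 5. The model flows

### 5.1. Comparison with a model

**Lemma 5.1 (Local stability).** *Put $\bar t=t+t_0$, where $t_0>0$. Let $\bar g$ be a complete flow with $|\nabla^j\mathrm{Rm}|\le C_j\bar t^{-1-j/2}$ and $\mathrm{inj}\ge c\sqrt{\bar t}$. There is $A$, depending only on these constants, with the following property.*

*Let $u$ be a function with $|\nabla u|_{\bar g}\le\bar t^{-1/2}$ and $\bar t\,\partial_tu\le-A$ on $U=\{u\ge0\}$. Let a limit flow $g$ agree with $\bar g$ on the initial slice of $U$. Assume one of the following:*

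*(i) both flows are regarded as flows on $\mathbb R^3$;*

*(ii) both are warped products with $\theta$ unwrapped to $\mathbb R$, and $\delta\ge A\sqrt{\bar t}$ on $U$.*

*Then on $\{u\ge A\}$ the flow $g$ is defined, and the $C^2$ norm of $\bar t^{-1}(g-\bar g)$ with respect to $\bar t^{-1}\bar g$ is at most $Ce^{-u}$.*

**Proof:** Let $\mathcal E(x,t)$ be the sum of the scale-invariant $C^{2,1/2}$ norms of $g-\bar g$ and $\mathrm{Ric}_g-\mathrm{Ric}_{\bar g}$ on the $\bar g$-ball of radius $\sqrt{\bar t}$ about $x$. For small $\epsilon$ define times $s_j$ by $s_j+t_0=(1+\epsilon)^jt_0$. We claim that

$$\mathcal E(x,t)\le\epsilon\,e^{-u(x,s_j)}\quad\text{if }t\le s_j\text{ and }u(x,s_j)\ge2.$$

This is trivial for $j=0$. Assume it for $j$, and rescale so that $s_j+t_0=1$.

Where $u(\cdot,s_j)\ge C$, the curvature of $g$ stays bounded on $[s_j,s_{j+1}]$. In case (i) this is Proposition 2.2, applied to the $g_k$. In case (ii) it is Proposition 2.2 while $t\le ct_0$, since $g_0$ has infinite injectivity radius, and Lemma 3.3 afterwards. Shi's estimates then bound $m(x)=\sup_{[s_j,s_{j+1}]}\mathcal E(x,\cdot)$ there.

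The difference of the Ricci tensors solves a linear parabolic system whose source is linear in $g-\bar g$ and its first two derivatives. The difference of the metrics is obtained from it by integration in time. Apply the Schauder estimates, and bound the $C^0$ term by integrating in time as well. This gives

$$m(x)\le Ce^{-u(x,s_j)}+C\epsilon\sup_{B(x,3)}m,$$

with $C$ independent of $\epsilon$. Fix $\epsilon$ with $C\epsilon\le e^{-4}$. Iteration yields $m\le Ce^{-u(\cdot,s_j)}$.

Finally, $u(x,s_j)\ge u(x,s_{j+1})+A\log(1+\epsilon)$ on $U$. So the claim holds for $j+1$ if $A$ is large. The bound on $m$ is the stated estimate. ∎

### 5.2. Two explicit solutions

**Example 5.2 (An expanding soliton).** Direct computation shows that the metrics

$$(1+2t)\,dx^2+\big((1+2t)\cosh^2x\big)^{1/\sqrt2}(dr^2+r^2d\theta^2)$$

satisfy $\partial_tg=-2\,\mathrm{Ric}-2(\sqrt2-1)\nabla^2\log\cosh x$. (For related explicit solitons see [2].) Reparametrizing $x$ gives a Ricci flow to which Lemma 5.1 applies with $t_0=\frac12$.

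In this flow, lengths in every plane $x=\text{const}$ are at least $(1+2t)^\gamma$ times Euclidean lengths, with equality at $x=0$. Here

$$\gamma=1/\sqrt8=0.3535\ldots$$

**Example 5.3 (A homogeneous solution).** Under the flow, the metric $dB^2+e^{4B}d\zeta^2+e^{2nB}d\theta^2$ stays diagonal and homogeneous. The three coordinate lengths are multiplied by

$$N,\qquad N^{2(n+2)/(n^2+4)},\qquad N^{n(n+2)/(n^2+4)},\qquad\text{where }N^2=1+2(n^2+4)t.$$

For $t\le e^{3n}$ the second factor is bounded independently of $n$. Lemma 5.1 applies, uniformly in $n$, with $t_0=1/(4n^2)$.

### 5.3. The valley flows

Let $n$ be large. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0<a\le b$, let $\Psi_{a,b}$ be the even convex function with $\Psi_{a,b}(0)=0$ and

$$\Psi_{a,b}'(x)=(1-\chi(x-n))\,a\tanh x+b\,\chi(x-n)\qquad(x\ge0).$$

We consider metrics of the form

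$$(dx+\xi\,dr)^2+e^{2F}dr^2+W(r)^2e^{2G}d\theta^2.\tag{5.1}$$

Let $1\le\lambda\le\frac{11}{10}$ and $0<\beta\le e^{-0.3n}$. The **valley flow** is the flow of bounded curvature that starts from (5.1), with $x,r,\theta\in\mathbb R$, $W=e^{\beta r}$, and

$$(F,G,\xi)=\Big(\Psi_{\lambda,2},\ \Psi_{1/n,\,n},\ \frac\beta n\,\chi(|x|-n-1)\,\mathrm{sgn}\,x\Big).\tag{5.2}$$

It is invariant under $x\mapsto-x$, and under translation of $r$ combined with scaling of $\theta$. So at each time

$$h=ds^2+e^{2\psi}dy^2,\qquad\phi=\beta y+v,$$

where $s,\psi,v$ and $y-r$ depend only on $(x,t)$, and $y=r$ at $x=0$. Write $\psi_0,v_0$ for the values at $x=0$. Put $\bar t=t+1/(4n^2)$ and $\tau=\frac12\log(1+t)$.

**Proposition 5.4 (Filling of a valley).** *The valley flow exists for all time, has $P\le1/(2\bar t)$, and satisfies the model bounds of Lemma 5.1 uniformly in $n,\lambda,\beta$. The functions $\psi$ and $v$ are nondecreasing in $|x|$. For $t\le e^{11n/5}$:*

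*(i) $\psi_0\ge\min\{\lambda n-C,\ \tau-n^{3/5}\}$;*

*(ii) $\tau-\lambda n-C\le v_0\le C\big(n^{3/5}+(\tau-\lambda n)_+\big)$;*

*(iii) $\bar t\,|\partial_ty|\le e^{-n/20}$ and $|y-r|\le1$;*

*(iv) for a fixed constant $C'$, the interval $|x|\le n+C'$ has $s$-length at most $Cn(1+\sqrt t)$, and $\psi\le\lambda n+C$ on it.*

**Proof:** We work on $x\ge0$. Put $q=\beta e^{-\psi}$, with value $q_0$ at $x=0$. The flow equations read

$$\begin{aligned}\Box\psi&=q^2,&\Box v&=q_0^2-2\int_0^xq^2\,dv,\\ \partial_t\log ds&=\psi_{ss}+\psi_s^2+v_{ss}+v_s^2,\qquad&\partial_ty&=2\beta\int_0^xe^{-2\psi}(dv-d\psi).\end{aligned}\tag{5.3}$$

On functions of $x$, the Laplacian is $\partial_s^2+(\psi_s+v_s)\partial_s$. The derivatives $\psi_x$ and $v_x$ solve homogeneous linear parabolic equations, so they stay nonnegative. In particular $v_0$ is nondecreasing in time, and $v\ge0$.

*Curvature.* We have $\Box\psi_s^2\le-2\psi_s^4$. Together with (3.4), this gives

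$$2P\le1/\bar t,\qquad2\psi_s^2\le1/\bar t,\qquad-S\le1/\bar t.$$

Up to terms $O(1/\bar t)$, the curvature components are $-\psi_{ss}$ and $-v_{ss}$, in a frame that is parallel along the $s$-lines.

Let $\Lambda\ge1$ be the larger of $1$ and the supremum of $\bar t\,|\mathrm{Rm}|$ over a compact time interval. Shi's estimates give $|\nabla\mathrm{Rm}|\le C(\Lambda/\bar t)^{3/2}$. Averaging over $s$-intervals of length $\epsilon\sqrt{\bar t/\Lambda}$ yields $\Lambda\le C\epsilon\Lambda+C\sqrt\Lambda/\epsilon$. So $\Lambda\le C$, and the flow exists for all time. The injectivity radius bound follows from the gradient bounds.

By (5.3), $\partial_tv\le C/\bar t$. For $t\le e^{11n/5}$, therefore, $v\le Cn$ on $[0,n+C']$ and $v\le Cn^2$ on $[0,2n]$.

*Barriers.* Assume provisionally that $J=\int_0^tq_0^2\,dt\le n^{-2}$. The functions $\psi-J-\frac2ne^{2J}v$ and $\frac2nv-\psi-J$ are subsolutions of the heat equation. Comparing with the initial data, we get

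$$2v/n-C\le\psi\le\lambda n+C+3v/n.\tag{5.4}$$

Also

$$\Box e^{-v/\sqrt n}\ge-\Big(q_0^2+\frac1{2n\bar t}\Big)e^{-v/\sqrt n},$$

and the coefficient has bounded time integral. Since $-\psi$ is a subsolution,

$$\lambda n-C-\psi\le Cn\,e^{-v/\sqrt n}.\tag{5.5}$$

Next, (5.3) gives

$$\partial_t\log(e^{-\psi-v}ds)=-2\psi_sv_s-q^2-q_0^2+2\int_0^xq^2\,dv\le2q_0^2v.$$

So $\int_0^{2n}e^{-\psi-v}ds\le C$. The function $\psi+v$ has gradient at most $C/\sqrt{\bar t}$, and it increases by at least $n$ across this interval. Hence the integral is at least $c\sqrt{\bar t}\,e^{-\psi_0-v_0}$. Since $\psi_0,v_0\ge0$, we conclude that

$$\psi_0+v_0\ge\tau-C.\tag{5.6}$$

If $v_0\ge\sqrt n\log n$, then (5.5) gives $\psi_0\ge\lambda n-C$. Otherwise (5.6) gives $\psi_0\ge\tau-n^{3/5}$. This proves (i). It also shows that $\bar t\,e^{-2\psi_0}\le Ce^{n/5}$. So $J$ is exponentially small, which justifies the provisional assumption.

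The lower bound in (ii) follows from (5.4) and (5.6). For the upper bound, note that $\partial_t\psi_0=-K+q_0^2\le1/(2\bar t)+q_0^2$. Hence $\psi_0\le\tau+C\log n$. By (5.5), $v_0\le C\sqrt n\log n$ as long as $\tau\le\lambda n-n^{3/5}$. After that we use $\partial_tv\le C/\bar t$.

By (5.3) and the lower bound in (5.4), $|\partial_ty|\le Cn^2\beta e^{-2\psi_0}$. This gives (iii). Finally, by (5.3), the length in (iv) has time derivative at most

$$[\psi_s+v_s]+\int(\psi_s\,d\psi+v_s\,dv)\le Cn/\sqrt{\bar t}.$$

The bound on $\psi$ in (iv) is (5.4). ∎

## 6. Creation of a deep basin

### 6.1. The initial metric

Let $Z$ and $Z'$ be large constants, to be chosen in this order. Put

$$L=e^{11n/10},\qquad t_1=(L/Z)^2,\qquad W_0=Z'\,t_1^{1/2-\gamma},\qquad E=e^{n^{2/3}}.$$

For large $n$ we have $e^{0.32n}\le W_0\le e^{0.33n}$.

Put $r_1=W_0+1$ and $\beta=2/(W_0+\frac32)$. Choose a smooth convex function $W$ with $W=r$ for $r\le W_0$ and $W=(W_0+\frac32)e^{\beta(r-r_1)}$ for $r\ge r_1$. This is possible because the slope $\frac32$ of the chord lies between the end slopes $1$ and $2$.

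Starting at $r_1$, lay off consecutive intervals $J_1,I_1,J_2,I_2,J_3,I_3$. Each $J_j$ has length $E$. Define $g_0$ on $\mathbb R^3$ by (5.1), with the following coefficients.

| Region | Length | $(F,G,\xi)$ |
|---|---|---|
| $r\le r_1$ | | $F=G=\frac1{\sqrt2}\log\cosh x$, $\ \xi=0$ |
| $I_1$ | $e^{n/10}$ | (5.2) with $\lambda=1$ |
| $I_2$ | $E$ | (5.2) with $\lambda=\frac{11}{10}-n^{-1/3}$ |
| $I_3$ | $e^{n/10}$ | (5.2) with $\lambda=1$ |

Beyond $I_3$ we keep the coefficients of $I_3$. Across each $J_j$ we interpolate linearly, using a translate of $\chi(r/E)$. Note that $e^{\lambda n}|I_j|=L$ in all three cases.

**Lemma 6.1 (The sign of the curvature).** *For large $n$, $g_0$ is a Cartan–Hadamard metric with $|\mathrm{Rm}|\le Cn^2$, and all derivatives of its curvature are bounded.*

**Proof:** Only the sign needs an argument. We must show that $K\le0$ and that $\mathcal H=\nabla^2w/w$ is positive semidefinite. For $r\le r_1$ this follows from the convexity of $W$ and $e^F$.

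Let $r\ge r_1$ and $|x|\ge1$. The $r$-derivatives of the coefficients enter the curvature with a factor $e^{-F}\le Ce^{-|x|/2}$. So, up to errors $O(n^C/E)$,

$$-K=F_{xx}+F_x^2,\qquad\mathcal H=\mathrm{diag}(G_{xx}+G_x^2,\ F_xG_x).$$

These quantities are at least $cn^{-2}$.

For $|x|\le1$ we have $\xi=0$, and $F,G$ are multiples of $\log\cosh x$ with coefficients in $[1/n,2]$. Thus $K<0$ and $\mathcal H_{11}\ge c/n$. With $\phi_r=\beta+G_r$,

$$\begin{aligned}\mathcal H_{12}&=e^{-F}\big(G_{xr}+\phi_r(G_x-F_x)\big)=O(|x|/E),\\ \mathcal H_{22}&=F_xG_x+e^{-2F}(G_{rr}+\phi_r^2-F_r\phi_r)\ge(c/n-C/E)\,x^2.\end{aligned}$$

So $\mathcal H\ge0$. ∎

### 6.2. Proof of Theorem 1.3

For each large $n$, let $g$ be a limit flow of $g_0$. We verify the hypotheses of Proposition 4.2 after rescaling $t_1$ to $1$. The constant $C_0$ will depend on $Z$ but not on $Z'$.

*Step 1: The axis is held back.* Compare $g$ with Example 5.2 by Lemma 5.1(i), using

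$$u=(W_0-r)(1+2t)^\gamma(t+\tfrac12)^{-1/2}-8A.$$

Given $T_0$, choose $Z'$ so large that for $t\le T_0t_1$ the two flows are very close on $\{r\le W_0/2\}$. By the minimum principle, $w$ stays bounded away from zero outside this cylinder. So the flow is defined there, and

$$\delta\ge\tfrac14W_0(1+2t)^\gamma\ge A\sqrt{1+t}\quad\text{for }r\ge W_0,\ t\le T_0t_1.$$

This gives (d). It also allows us to use Lemma 5.1(ii) on $\{r\ge W_0\}$.

*Step 2: The valleys and their upper walls.* From now on $t\le t_1$ and $\bar t=t+1/(4n^2)$. Put

$$z(t)=\min\{cL/\sqrt{\bar t},\ n^3\},\qquad m(t)=2A\int_0^t\frac{dt}{z\bar t}.$$

Fix $Z$ so large that $m(t_1)\le\frac1{20}$ and $z(t_1)\gg A$.

Let $c_j$ be the midpoint of $I_j$. Over $I_j$, compare $g$ with the corresponding valley flow, with $\theta$ rescaled, using

$$u=z\Big(\frac14-\frac{|y-c_j|}{|I_j|}-m\Big).$$

This function is admissible by Proposition 5.4(i) and (iii). So near the curves $\{y=c_j\}$ the error is at most $Ce^{-z/10}$.

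Let $I$ be the interval from the start of $I_1$ to the end of $I_3$, and put $B=|x|+\beta(r-r_1)/n$. Where $r\in I$ and $|x|\ge n+2$, the function $F-2|x|$ depends only on $r$, and $\phi-nB$ is constant. There $g_0$ is exactly the metric of Example 5.3, with $\zeta$ a function of $r$. This is the purpose of the term $\xi$. Compare with that flow using

$$u=\min\Big\{n(B-n-3)-A\log(4n^2\bar t),\ \ z\big(e^{-n/10}\,\mathrm{dist}(r,\mathbb R\setminus I)-m\big)\Big\}.$$

For a suitable constant $C'$, the error on $\{B=n+C'\}$ between the curves $y=c_1$ and $y=c_3$ is at most

$$\epsilon(t)=C\big(e^{-z(t)/10}+e^{-n}\big).$$

The function $\epsilon$ is small and nondecreasing, and $\int_0^{t_1}\epsilon\,dt/\bar t\le C$.

*Step 3: The area of the basin.* Let $Q_t$ be the quadrilateral bounded by the curves $y=c_1$, $y=c_3$ and the two components of $B=n+C'$. We have no model for $g$ over $J_2$ and $J_3$, but we have one along all of $\partial Q_t$. The maximum principle gives

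$$P\le\frac{1+C\epsilon(t)}{2\bar t}\quad\text{on }Q_t.\tag{6.1}$$

In the models, the sides of $Q_t$ are geodesics and horocycles. So their geodesic curvature in $g$ is at most $C/\sqrt{\bar t}$. By Example 5.3 and Proposition 5.4(iv), their total length is at most $C(L+n\sqrt{\bar t})$. By Proposition 5.4(iii) and (iv), their motion sweeps out area at rate at most $CL/\sqrt{\bar t}$.

Now (3.4) and Gauss–Bonnet give

$$\frac d{dt}\mathrm{Area}\,Q_t\le\frac{1+C\epsilon}{2\bar t}\,\mathrm{Area}\,Q_t+C\Big(n+\frac L{\sqrt{\bar t}}\Big).$$

Since $\mathrm{Area}\,Q_0\le CL$, integration yields

$$\mathrm{Area}\,Q_{t_1}\le CnL\sqrt{t_1}=CZn\,t_1.$$

Together with (6.1), this is (a) for $Q=Q_{t_1}$.

*Step 4: The depth of the basin.* For $t_1/2\le t\le t_1$ we have $\tau=\frac{11}{10}n+O(1)$. By Proposition 5.4(ii) and Example 5.3,

$$\phi\ge\log W_0+\frac n{10}-C\quad\text{on }\partial Q_t.$$

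At the point $x_0$ with $x=0$ and $r=c_2$, the same proposition gives

$$\phi(x_0,t)\le\log W_0+Cn^{2/3}\qquad(t\le t_1).$$

At time $t_1$, let $\Gamma$ be the arc of $\{y=c_2\}$ from $x_0$ to the first point $x_1$ where $\phi=\log W_0+n/20$. Then (b) holds.

The curvature and area bounds in (c) follow from Step 2. By (6.1), the distance from $\Gamma$ to $\partial Q_t$ is at least $cn\sqrt{t_1}$ for $t_1/2\le t\le t_1$. This gives the rest of (c).

On $\Gamma$ we have $w\le e^{0.4n}\le e^{-n/2}\sqrt{t_1}$, and $\Gamma$ has length at most $Cn\sqrt{t_1}$. This gives the first part of (e).

*Step 5: The spanning disc.* In the plane $x=0$, let $\mathcal O_j$ be the circle of radius $W_0-A'2^{j(1/2-\gamma)}$, where $A'$ is a large constant and $Z'\gg A'$. By Step 1, the disc that it bounds is close to the soliton for $t\le2^j$. Hence $w\le CW_0(1+t)^\gamma$ on $\mathcal O_j$ for these times. Moreover, at time $2^j$ the annulus between $\mathcal O_j$ and $\mathcal O_{j+1}$ has area at most $CW_02^{j(\gamma+1/2)}$.

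For $2^{j-1}\le t\le2^j$, apply (F3) to the least area of an annulus joining $\mathcal O_j$ to the orbit of $x_0$. For $t\le1$ use $\mathcal O_0$. We may take $t'=cn^{-2}$, and we bound the boundary curvature by (3.5). The initial area is at most $CW_0e^{n/10}$. So at time $t_1$ the area is at most

$$Ct_1^{3/4}\Big(n^2W_0e^{n/10}+W_0e^{Cn^{2/3}}+t_1^{1/4}+W_0\sum_{2^j\le2t_1}2^{j(\gamma-1/4)}\Big).$$

The first two terms in the bracket are less than $e^{0.44n}\ll t_1^{1/4}$. Since $\gamma>\frac14$, the last is at most $CZ't_1^{1/4}$.

Add the disc bounded by the last circle, whose area is at most $CZ'^2t_1$. We obtain $a(x_0,t_1)\le CZ'^2t_1$, which completes (e).

To summarize the choices, $Z$ determines $C_0$, then $C_0$ determines $T_0$, and $T_0$ determines $Z'$. Letting $n\to\infty$ contradicts Proposition 4.2. So the assumption made in Section 3.2 is false, and Theorem 1.3 is proved. ∎

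## 7. Cartan–Hadamard manifolds and closed hyperbolic manifolds

We now place smaller and smaller copies of $B^*$ in a single manifold.

**Proof of Theorem 1.2:** We construct pointed Cartan–Hadamard manifolds $(X_j,o)$ of bounded curvature with $\sup\sec<-1$. Let $X_1$ have constant curvature $-2$.

Choose $\epsilon_j\to0$ so that $\epsilon_j^2g^*$ has $\sec\le-4$. Let $-\kappa_j^2$ be its curvature at infinity.

Given $X_j$ and a radius $\rho_j$, apply Lemma 3.1 with a function $\Theta$ that equals $1$ for $d\le\rho_j$ and then bends quickly to the slope $-\kappa_j$. By (3.1), the resulting manifold still has $\sup\sec<-1$. It contains $B(o,\rho_j)$, and it is standard at infinity with curvature $-\kappa_j^2$. By Hessian comparison, its curvature bound does not depend on $\rho_j\ge1$.

From the hyperbolic end of this manifold remove a half-space disjoint from $B(o,\rho_j)$. From the end of $(\mathbb R^3,\epsilon_j^2g^*)$ remove a half-space disjoint from $B^*$. Glue what remains along the two totally geodesic planes. The result is $X_{j+1}$. It contains both $B(o,\rho_j)$ and a copy of $(B^*,\epsilon_j^2g^*)$.

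Choose each $\rho_j\ge\rho_{j-1}+1$ so large that $B(o,\rho_j)$ contains all the earlier copies, and so that $\Phi$ exceeds the curvature bound of $X_{j+1}$ on $[\rho_j,\infty)$. The increasing union of the balls $B(o,\rho_j)$ is complete and simply connected. It has $\sec\le-1$, so it is diffeomorphic to $\mathbb R^3$. It satisfies $|\mathrm{Rm}|\le\Phi(d(o,\cdot))$ outside $B(o,\rho_1)$.

Suppose this manifold started a complete Ricci flow on $[0,T]$. By Theorem 1.3 and parabolic rescaling, $T<\epsilon_j^2T^*$ for every $j$. So $T=0$. ∎

The ball $B^*$ can also be placed in a closed manifold; compare Problem 9 of Rubinstein [18].

**Corollary 7.1.** *Every closed hyperbolic three-manifold has a finite cover carrying a negatively curved metric whose Ricci flow becomes singular in finite time.*

**Proof:** By residual finiteness there are finite covers containing arbitrarily large embedded hyperbolic balls. Since $g^*$ is standard at infinity, after scaling we can replace such a ball by a region of $g^*$ that contains $B^*$. Now apply Theorem 1.3. ∎
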